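\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.4in]{geometry}
\newtheorem{Claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\val}{\mathrm{val}}

\begin{document}
\mainmatter
\title{3-Dimensional Matching Is Hard to Approximate within 1.061}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study how well the $k$-Set Packing problem can be approximated when $k$ is small. For $k=3$, local improvements give the ratio $\frac43+\epsilon$ \cite{cygan,fy}, while the hardness factor has stood at $\frac{95}{94}\approx1.0106$ for two decades \cite{cc}.

In this paper, we show that it is NP-hard, under randomized reductions, to decide whether a 3-Dimensional Matching instance has a perfect matching or every matching misses more than $5.77\%$ of the elements. Hence the problem is hard to approximate within $1.061$. The construction works for every $k$ and gives $1.078$, $1.107$ and $1.161$ for $k=4,5,6$. Under the Unique Games Conjecture these three factors rise to $1.129$, $1.210$ and $1.291$. The factor $1.061$ is also an unconditional integrality gap for linearly many levels of the sum-of-squares hierarchy. Our reduction uses no amplifiers. It ties the occurrences of a variable together by random cycles, and it bounds the matchings of the whole instance in a single count.
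\end{abstract}

\section{Introduction}

An instance of the $k$-Set Packing problem is a collection $\mathcal S$ of sets with at most $k$ elements each. We look for a largest \emph{matching}, that is, a subcollection of pairwise disjoint sets. In the special case of $k$-Dimensional Matching ($k$DM), the universe consists of $k$ parts of equal size and every set has one element in each part. The case $k=3$ is one of Karp's NP-complete problems \cite{karp}.

Local improvements achieve the ratio $\frac k2+\epsilon$ \cite{hs}. Larger improvements lead to $\frac{k+2}{3}$ \cite{hall,sw} and to $\frac{k+1}{3}+\epsilon$, obtained by Cygan \cite{cygan} and by F\"urer and Yu \cite{fy}. The latter authors ask for the true approximability of the problem and for a better understanding of its LP and SDP relaxations. As $k\to\infty$, the threshold is now known to be $(\frac14+o(1))k$ \cite{hm,hu}. This leaves small $k$ open. For 3DM, the best published ratio is still $\frac43+\epsilon$, and the hardness factor is $\frac{95}{94}$ \cite{cc}.

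In this paper, we raise the hardness factor of 3DM to $1.061$, so its excess over 1 grows almost sixfold. The gap holds even for instances promised to have a perfect matching in the yes-case. Table~\ref{tab:main} lists our results for small $k$. All of them carry over to problems that contain $k$DM, such as $k$-Set Packing and $k$-Matroid Intersection.

\begin{table}[h]
\centering
\caption{Hardness factors for $k$DM. The first row is from \cite{cc,hss03}.}
\label{tab:main}
\begin{tabular}{l|ccccc}
$k$ & 3 & 4 & 5 & 6 & 7\\ \hline
previous & \ 1.010\ \ & \ 1.021\ \ & \ 1.034\ \ & \ 1.045\ \ & \ 1.045\ \ \\
this paper & \bf 1.061 & \bf 1.078 & \bf 1.107 & \bf 1.161 & \bf 1.222\\
this paper, under Unique Games\ \ & -- & 1.129 & 1.210 & 1.291 & 1.369
\end{tabular}
\end{table}

The earlier reductions represent each variable of a constraint system by an amplifier or a disperser. Such a gadget guarantees, for each variable separately, that inconsistent values do not pay. For small $k$ this guarantee is expensive, and most of the gap is lost. We drop it. For $k=3$, our gadget is a union of cycles and contains no sets of its own. An optimal matching may well cut these cycles into short inconsistent pieces. We show that if the cycles are random, the pieces of different variables are too unlikely to fit together. The count that proves this treats all variables and all constraints at once, and it uses the hardness of the constraint system only as a black box.

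Our reductions are randomized, while those behind the first row of Table~\ref{tab:main} are deterministic. We do not determine the threshold for any fixed $k$.

{\bf Related works.} Kann \cite{kann} proved that 3DM is APX-hard, and Petrank \cite{petrank} placed the gap at perfect matchings. Chleb\'ik and Chleb\'ikov\'a \cite{cc} obtained $\frac{95}{94}$ for $k=3$ and $\frac{48}{47}$ for $k=4$. Hazan, Safra and Schwartz obtained $\frac{30}{29}$ and $\frac{23}{22}$ for $k=5,6$ \cite{hss03}, and $\Omega(k/\log k)$ in general \cite{hss06}. Like them, we create one set for each solution of each constraint. The cycle gadget goes back to the textbook NP-completeness proof for 3DM \cite{gj}. Union bounds over randomly sparsified instances are used in \cite{trevisan,lm,lst} when the degree is a large constant. For large $k$ they yield the factors $\frac{k}{12}$ \cite{lst}, $\frac k8$ \cite{mz} and $\frac k4$ \cite{hm,hu}, up to lower order terms, and these supersede our bounds in that range. The function $\psi$ in our analysis is the Bethe entropy of bipartite matchings, whose concavity was established by Vontobel \cite{vontobel}. On the side of relaxations, Chan and Lau \cite{cl} bound the gap of the theta function by $\frac{k+1}{2}$.

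Section 2 collects the hardness results and estimates that we need. Section 3 describes the construction and bounds its matchings. Section 4 derives the main results. Section 5 proves the lower bound under the Unique Games Conjecture, and Section 6 lists open questions.

\section{Preliminaries}

We write $\nu(\mathcal S)$ for the size of a maximum matching. Collections may list a set more than once, which does not affect $\nu$. We call a gap problem \emph{hard} if there is a randomized polynomial-time reduction to it from SAT that always maps satisfiable formulas to yes-instances, and maps unsatisfiable ones to no-instances with probability at least $\frac23$. A polynomial-time algorithm for a hard problem implies $NP=ZPP$, and a randomized one implies $NP\subseteq BPP$.

\subsection{Hard constraint systems}

Let $k\ge3$ and let $q$ be a prime power. A linear code $C\subseteq\F_q^k$ is \emph{admissible} if it has the following two properties.
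\begin{itemize}
\item[(A1)] Any two coordinates of a uniformly random codeword are independent and uniform.
\item[(A2)] Every codeword has a zero coordinate.
\end{itemize}
The main example is $C=\{000,011,101,110\}$.

A \emph{$C$-system} $\Phi$ consists of disjoint sets of variables $V_1,\dots,V_k$ and a list of constraints. A constraint $c$ is given by variables $v_1\in V_1,\dots,v_k\in V_k$ and a shift $b\in\F_q^k$. Its \emph{solutions} are the tuples $\sigma\in b+C$. An assignment $x$ satisfies $c$ if $(x_{v_1},\dots,x_{v_k})$ is a solution. Let $\val(\Phi)$ be the largest fraction of constraints satisfied by one assignment. In the main example, $\Phi$ is a system of parity equations with three variables each.

\begin{theorem}[\cite{hastad} for the main example, \cite{chan} in general]
\label{thm:csp}
Let $C$ satisfy (A1) and let $\epsilon>0$. It is NP-hard to distinguish $C$-systems with $\val(\Phi)\ge1-\epsilon$ from those with $\val(\Phi)\le|C|/q^k+\epsilon$.
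\end{theorem}

Weights on constraints are replaced by repetitions in the usual way. H\aa stad's theorem is normally stated without the partition of the variables. To obtain it, replace each variable by three copies and each equation by its six orderings. This does not decrease the value. Assignments $f,g,h$ of $\pm1$ to the three copies satisfy a fraction $\frac12+\frac12T(f,g,h)$ of the equations, where $T$ is a symmetric trilinear form. Suppose the original value is at most $\frac12+\epsilon$. Independent rounding and $T(-w,-w,-w)=-T(w,w,w)$ give $|T(w,w,w)|\le2\epsilon$ for all $w$ with entries in $[-1,1]$. By polarization, $|T(f,g,h)|\le9\epsilon$, so the new value is at most $\frac12+5\epsilon$.

\subsection{Entropy estimates}

For $t\in[0,1]$ let $H(t)=-t\ln t-(1-t)\ln(1-t)$, with $0\ln0=0$. For a probability vector $\theta$, $H(\theta)$ is its Shannon entropy in nats. We use the standard bounds
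\begin{equation}
\label{eq:binom}
\binom{n}{\theta_1n,\dots,\theta_rn}\le e^{nH(\theta)},\qquad \binom{n}{tn}\ge\frac{e^{nH(t)}}{n+1}.
\end{equation}
For an integer $q\ge2$ and $t\in[0,1]$, define
\[
\psi(t)=(1-t)\ln(1-t)-t\ln t,\qquad B_q(t)=(q-t)\ln\Big(1-\frac tq\Big)-(1-t)\ln(1-t).
\]

\begin{lemma}
\label{lem:psi}
(1) $B_q$ is concave on $[0,1]$, and $B_q(t)\le-(1-\frac1q)\frac{t^2}{2}$.

(2) If $a_1,\dots,a_q\ge0$ have sum $t\le1$, then $\sum_i\psi(a_i)-\psi(t)\le t\ln q+B_q(t)$.
\end{lemma}

\begin{proof}
We have $B_q(0)=B_q'(0)=0$ and $B_q''(t)=-\frac{q-1}{(q-t)(1-t)}\le-(1-\frac1q)$. This gives (1).

For (2), note that $\psi'(a)=-\ln(a(1-a))-2$. If $a>b>0$ and $a+b\le1$, then $a(1-a)-b(1-b)=(a-b)(1-a-b)\ge0$, so $\psi'(a)\le\psi'(b)$. Hence replacing two of the $a_i$ by their mean does not decrease $\sum_i\psi(a_i)$. Among the maximizers with sum $t$, one with least $\sum_ia_i^2$ therefore has all $a_i=t/q$. Finally, $q\psi(t/q)-\psi(t)=t\ln q+B_q(t)$. $\square$
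\end{proof}

\section{Set Systems from Random Cycles}

In this section, we turn a $C$-system into an instance of $k$DM with one element for each occurrence of a variable. Fix an admissible code $C$.

\subsection{The new construction}

Let $\Phi$ be a $C$-system with $N$ constraints. For a variable $v$, let $O_v$ be the set of constraints that contain $v$, and let $n_v=|O_v|$. Thus $\sum_vn_v=kN$.

\begin{definition}[The instance $\mathcal S(\Phi)$]
For each variable $v$, create a set $E_v$ of $n_v$ new elements. For each value $a\in\F_q$, choose a uniformly random bijection $\pi_{v,a}:O_v\to E_v$. All these choices are independent. For each constraint $c$ on variables $v_1,\dots,v_k$ and each solution $\sigma$ of $c$, the collection $\mathcal S(\Phi)$ contains the set
\[
S(c,\sigma)=\{\pi_{v_1,\sigma_1}(c),\dots,\pi_{v_k,\sigma_k}(c)\}.
\]
\end{definition}

The $i$-th part is $\bigcup_{v\in V_i}E_v$, which has $N$ elements. For $q=2$, the two bijections arrange the occurrences of $v$ in cycles, with one element between consecutive occurrences. An occurrence takes the element on its left for the value 0, and the element on its right for the value 1.

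\begin{lemma}
\label{lem:basic}
The following hold for every choice of the bijections.
\begin{itemize}
\item[(1)] Every element lies in $|C|$ sets, counted with repetitions.
\item[(2)] Any two sets of the same constraint intersect.
\item[(3)] If two sets of different constraints intersect, then their solutions give different values to a common variable.
\item[(4)] $\nu(\mathcal S(\Phi))\ge\val(\Phi)N$.
\end{itemize}
\end{lemma}

\begin{proof}
For each value $a$, an element of $E_v$ is the image of one constraint under $\pi_{v,a}$. By (A1), $|C|/q$ solutions of this constraint give $v$ the value $a$. This proves (1). Two solutions of a constraint differ by a codeword, so they agree in some coordinate by (A2). This proves (2). Statement (3) holds because each $\pi_{v,a}$ is injective. By (3), the constraints satisfied by one assignment yield disjoint sets, which gives (4). $\square$
\end{proof}

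\subsection{Analysis}

\begin{theorem}
\label{thm:sound}
Suppose that $\val(\Phi)\le s$ and that every variable occurs at least $L\ge2$ times. Let $M=\beta N$ be an integer with $0<\beta\le1$. Then $\mathcal S(\Phi)$ has a matching of size $M$ with probability at most
\[
\exp\Big(N\Big(H(\beta)+\beta\ln(sq^k)+kB_q(\beta)+2qk\frac{\ln(L+1)}{L}\Big)\Big).
\]
\end{theorem}

Before the proof, we fix some terms. A \emph{selection} consists of $M$ distinct constraints and one solution for each of them. The solutions need not be consistent with each other. By Lemma~\ref{lem:basic}(2), every matching of size $M$ comes from a selection. The \emph{profile} of a selection lists, for each variable $v$ and value $a$, the number $m_{v,a}$ of selected constraints whose solution gives $v$ the value $a$. Given a profile, put
\[
m_v=\sum_am_{v,a},\qquad \alpha_{v,a}=\frac{m_{v,a}}{n_v},\qquad \beta_v=\frac{m_v}{n_v},\qquad \theta_v(a)=\frac{m_{v,a}}{m_v}.
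\]
If $m_v=0$, let $\theta_v$ be uniform. Note that $\sum_vn_v\beta_v=kM$.

\begin{proof}[Theorem \ref{thm:sound}]
Fix a profile that belongs to some selection. The value of $\Phi$ enters only through the following claim, which we prove below.

\begin{Claim}
\label{claim:count}
At most $\binom NMs^M\prod_ve^{m_vH(\theta_v)}$ selections have this profile.
\end{Claim}

Consider one such selection. In $E_v$, the sets that give $v$ the value $a$ occupy a uniformly random subset of size $m_{v,a}$. These $q$ subsets are independent. They are pairwise disjoint with probability
\[
P_v=\binom{n_v}{(m_{v,a})_{a\in\F_q},\ n_v-m_v}\Big/\prod_a\binom{n_v}{m_{v,a}}.
\]
The selection is a matching with probability $\prod_vP_v$. By (\ref{eq:binom}),
\[
\ln P_v\le n_v\Big(\sum_a(1-\alpha_{v,a})\ln(1-\alpha_{v,a})-(1-\beta_v)\ln(1-\beta_v)\Big)+q\ln(n_v+1).
\]
We also have $m_vH(\theta_v)=n_v\big(\beta_v\ln\beta_v-\sum_a\alpha_{v,a}\ln\alpha_{v,a}\big)$. Adding the two and applying Lemma~\ref{lem:psi}(2), we get
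\begin{align*}
m_vH(\theta_v)+\ln P_v&\le n_v\Big(\sum_a\psi(\alpha_{v,a})-\psi(\beta_v)\Big)+q\ln(n_v+1)\\
&\le n_v\big(\beta_v\ln q+B_q(\beta_v)\big)+q\ln(n_v+1).
\end{align*}
The weights $n_v$ sum to $kN$, and the weighted mean of the $\beta_v$ is $\beta$. Since $B_q$ is concave,
\[
\sum_vn_v\big(\beta_v\ln q+B_q(\beta_v)\big)\le kN\big(\beta\ln q+B_q(\beta)\big).
\]
By Claim~\ref{claim:count}, the expected number of selections with our profile that are matchings is therefore at most
\[
\exp\big(N(H(\beta)+\beta\ln(sq^k)+kB_q(\beta))\big)\prod_v(n_v+1)^q.
\]
There are at most $\prod_v(n_v+1)^q$ profiles. As $\frac{\ln(n+1)}{n}$ is decreasing, we have $\sum_v\ln(n_v+1)\le kN\frac{\ln(L+1)}{L}$. Summing over the profiles proves the theorem. $\square$
\end{proof}

\begin{proof}[Claim \ref{claim:count}]
Draw an assignment by giving each variable $v$ an independent value with distribution $\theta_v$. A constraint $c$ on $v_1,\dots,v_k$ is satisfied with probability
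\[
p_c=\sum_{\sigma}\prod_{i=1}^k\theta_{v_i}(\sigma_i),
\]
where $\sigma$ ranges over the solutions of $c$. No assignment satisfies more than $sN$ constraints, so $\sum_cp_c\le sN$.

Give each pair $(c,\sigma)$ the weight $\prod_i\theta_{v_i}(\sigma_i)$, and give a selection the product of the weights of its pairs. The total weight of all selections, of any profile, is
\[
\sum_{|D|=M}\ \prod_{c\in D}p_c\ \le\ \binom NM\Big(\frac1N\sum_cp_c\Big)^M\ \le\ \binom NMs^M.
\]
Here $D$ ranges over sets of constraints, and the first step is Maclaurin's inequality. Every selection with the given profile has weight exactly
\[
\prod_v\prod_a\theta_v(a)^{m_{v,a}}=\prod_ve^{-m_vH(\theta_v)}.
\]
Dividing the total by this weight gives the claim. $\square$
\end{proof}

\section{The Reduction and Main Results}

\subsection{Obtaining a perfect matching}

Theorem~\ref{thm:csp} provides only almost satisfiable systems. A small number of extra elements removes this defect.

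\begin{lemma}
\label{lem:pad}
Let $\mathcal S$ be a $k$DM instance with parts of size $N$, and let $\epsilon>0$. In polynomial time we can build an instance $\mathcal S'$ with parts of size at least $N$ such that $\nu(\mathcal S')\le\nu(\mathcal S)+k\epsilon N$, and such that $\mathcal S'$ has a perfect matching if $\nu(\mathcal S)\ge(1-\epsilon)N$.
\end{lemma}

\begin{proof}
Let $h=\lfloor\epsilon N\rfloor$. Add $(k-1)h$ new elements to each part. Add all sets that have one element in each part and at most one old element. Each added set uses at least $k-1$ of the $k(k-1)h$ new elements, so a matching contains at most $kh$ of them.

Suppose a matching of $\mathcal S$ leaves $j\le h$ elements uncovered in each part. Cover each of these by an added set. This takes $(k-1)j$ new elements from each part. Equally many new elements remain in all parts, and we match them among themselves. $\square$
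\end{proof}

\subsection{Main results}

For an admissible code $C\subseteq\F_q^k$, define
\[
F_C(\beta)=H(\beta)+\beta\ln|C|+kB_q(\beta).
\]

\begin{theorem}
\label{thm:general}
Let $0<\beta<1$ satisfy $F_C(\beta)<0$, and let $\epsilon>0$. The following problems on $k$DM instances are hard, where $N$ is the size of a part.
\begin{itemize}
\item[(1)] Distinguish $\nu\ge(1-\epsilon)N$ from $\nu<\beta N$, when every element lies in at most $|C|$ sets.
\item[(2)] Distinguish $\nu=N$ from $\nu<\beta N$.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that $\epsilon$ is as small as we like. Take $\Phi$ from Theorem~\ref{thm:csp}, delete unused variables, and repeat every constraint $L$ times for a large constant $L$. This preserves the value. Output $\mathcal S(\Phi)$. The yes-case and the degree bound follow from Lemma~\ref{lem:basic}.

In the no-case, apply Theorem~\ref{thm:sound} with $s=|C|/q^k+\epsilon$ and $M=\lceil\beta N\rceil$. As $\epsilon\to0$ and $L\to\infty$, the coefficient of $N$ in the exponent tends to $F_C(\beta)<0$. Since $N\ge L$, suitable constants make the probability of $\nu\ge\beta N$ at most $\frac13$. This proves (1).

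For (2), choose $\beta'<\beta$ with $F_C(\beta')<0$. Use (1) with $\beta'$ and $\epsilon\le(\beta-\beta')/k$, and apply Lemma~\ref{lem:pad}. $\square$
\end{proof}

\begin{theorem}
\label{thm:3dm}
It is hard to distinguish 3DM instances with a perfect matching from those in which every matching covers less than $94.23\%$ of the elements. Unless $NP\subseteq BPP$, no randomized polynomial-time algorithm approximates 3DM within $1.061$, even if every element lies in at most four triples.
\end{theorem}

\begin{proof}
For $C=\{000,011,101,110\}$ we have
\[
F_C(0.9423)\approx0.22059+1.30631-1.52766<-0.0007,
\]
and $1/0.9423>1.0612$. Apply both parts of Theorem~\ref{thm:general}. $\square$
\end{proof}

\begin{theorem}
\label{thm:k}
For $k=4,5,6,7$, it is hard to approximate $k$DM within $1.078$, $1.107$, $1.161$ and $1.222$ respectively. For every $k$ with $k>8\ln k$, it is hard to approximate within $\frac{k}{8\ln k}$.
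\end{theorem}

\begin{proof}
Take $k$ distinct points that span the projective space over $\F_q^r$ and include all points of some line. Use them as the columns of a generator matrix of $C$, so that $|C|=q^r$. The points are distinct, which gives (A1). Every linear form vanishes at some point of the line, which gives (A2).

Such points exist for $(k,q,r)=(4,3,2)$, $(5,4,2)$, $(6,2,3)$ and $(7,2,3)$. The appendix evaluates $F_C$ in these cases.

They also exist for every $k$ with $q=2$ and $r=\lceil\log_2(k+1)\rceil$, and then $|C|\le2k$. By Lemma~\ref{lem:psi}(1) and $H(\beta)\le\beta\ln(e/\beta)$,
\[
F_C(\beta)\le\beta\Big(\ln\frac{2ek}{\beta}-\frac{k\beta}{4}\Big).
\]
For $\beta=\frac{8\ln k}{k}$, the right-hand side is $\beta\ln\frac{e}{4\ln k}<0$. $\square$
\end{proof}

The gap at perfect matchings also applies to covering, where the previous factor was $\frac{100}{99}$ \cite{cc}.

\begin{corollary}
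Set Cover with sets of size 3 is hard to approximate within $1.028$.
\end{corollary}

\begin{proof}
In the yes-case of Theorem~\ref{thm:3dm}, $N$ triples cover the $3N$ elements. In the no-case, consider a cover by $t$ triples and a maximal matching inside it, of size $m<0.9423N$. Every other triple of the cover adds at most two elements. Hence $3N\le3m+2(t-m)$, and $t>1.028N$. $\square$
\end{proof}

Finally, the construction gives an SDP lower bound that needs no complexity assumption. A \emph{pseudo-expectation of degree $d$} for a system of polynomial equations is a linear functional $\tilde\E$ on the polynomials of degree at most $d$. It maps 1 to 1, is nonnegative on squares, and vanishes on the multiples of the equations. The degree-$d$ sum-of-squares relaxation of 3DM maximizes $\tilde\E\sum_Sy_S$ for the equations $y_S^2=y_S$, and $y_Sy_T=0$ for distinct intersecting $S$ and $T$.

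\begin{corollary}
There are $\alpha>0$ and arbitrarily large 3DM instances with $\nu<0.9423N$ on which the sum-of-squares relaxation of degree $\alpha N$ has value at least $N$.
\end{corollary}

\begin{proof}
Grigoriev \cite{grigoriev} and Schoenebeck \cite{schoenebeck} show the following. For every $\epsilon>0$ there are systems of $O(n)$ parity equations in $n$ Boolean variables, three per equation, that have value at most $\frac12+\epsilon$ and a pseudo-expectation of degree $\Omega(n)$.

Make such a system tripartite as in Section 2.1 and repeat its equations $L$ times. Giving all copies of a variable the same value lifts the pseudo-expectation to the new system $\Phi$, which has $N=O(n)$ constraints. By Theorem~\ref{thm:sound}, some choice of the bijections gives $\nu(\mathcal S(\Phi))<0.9423N$.

Substitute for $y_{S(c,\sigma)}$ the cubic polynomial indicating that the variables of $c$ take the values $\sigma$. Two distinct intersecting sets disagree on some variable, by Lemma~\ref{lem:basic}(3) if their constraints differ and trivially otherwise. So the equations of the relaxation hold. The four polynomials of each constraint have pseudo-expectations summing to 1, so the value is $N$. $\square$
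\end{proof}

\section{Lower bound under the Unique Games Conjecture}

In this section, we improve the factors for $k\ge4$ under a stronger assumption. Define
\[
F_k^*(\beta)=H(\beta)+\beta\ln k-(k-1)H(\beta/k)=H(\beta/k)+B_k(\beta).
\]
This function vanishes at 0. It is concave, because its second derivative is $\frac{k-1}{\beta(k-\beta)}-\frac{1}{\beta(1-\beta)}<0$.

A \emph{unique game} is a bipartite graph on sides $A$ and $B$, regular on $A$, with a permutation $\rho_{uv}$ of $[R]$ on each edge. A labeling $\ell$ satisfies the edge $uv$, where $u\in A$, if $\ell(v)=\rho_{uv}(\ell(u))$. The Unique Games Conjecture \cite{khot} states that for every $\delta>0$ there is an $R$ for which it is NP-hard to distinguish games of value at least $1-\delta$ from games of value at most $\delta$.

\begin{theorem}
\label{thm:ugc}
Assume the Unique Games Conjecture. Let $k\ge3$, $\epsilon>0$, and let $0<\beta<1$ satisfy $F_k^*(\beta)<0$. Then it is hard to distinguish $\nu\ge(1-\epsilon)N$ from $\nu<\beta N$ for $k$DM instances in which every element lies in at most $k$ sets.
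\end{theorem}

The appendix derives the last row of Table~\ref{tab:main} from this theorem. Before proving it, we state two known results.

Put $c=\frac{k-1}{k}$. Equip $\{0,1\}^R$ with the product measure in which a bit is 1 with probability $\frac1k$. Let $T$ be the noise operator that resamples each bit with probability $\gamma$. For $g:\{0,1\}^R\to[0,1]$, let $Q_g$ be the multilinear polynomial expressing $Tg$ in the normalized bits $(kx_j-1)/\sqrt{k-1}$. For $\omega$ uniform in $[k]^R$, let $y^i\in\{0,1\}^R$ indicate the coordinates $j$ with $\omega_j=i$. Let $G^1,\dots,G^k$ be jointly Gaussian standard vectors in $\mathbb R^R$, independent across coordinates, with $\E[G^i_jG^{i'}_j]=-\frac1{k-1}$ for $i\ne i'$. They have the same covariances as the normalized bits of $y^1,\dots,y^k$.

\begin{lemma}[Invariance principle \cite{moo,im}]
\label{lem:inv}
For every Lipschitz function $\Psi:\mathbb R^k\to\mathbb R$ and all $\gamma,\eta>0$, there is a $\tau>0$, independent of $R$, with the following property. If all influences of $Tg_1,\dots,Tg_k$ are at most $\tau$, then
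\[
\big|\E\,\Psi\big(Tg_1(y^1),\dots,Tg_k(y^k)\big)-\E\,\Psi\big(Q_{g_1}(G^1),\dots,Q_{g_k}(G^k)\big)\big|\le\eta.
\]
\end{lemma}

\begin{lemma}[Geometric Brascamp--Lieb inequality \cite{ball,barthe}]
\label{lem:bl}
For measurable $h_1,\dots,h_k\ge0$, we have $\E\prod_ih_i(G^i)\le\prod_i\big(\E\,h_i(G^i)^{1/c}\big)^c$.
\end{lemma}

The second lemma is the Gaussian form of that inequality for the regular simplex. Indeed, $G^i_j=\langle e_i,\Gamma_j\rangle$, where the $\Gamma_j$ are independent standard Gaussians in $\mathbb R^{k-1}$, and the unit vectors $e_i$ point to the vertices of the simplex and satisfy $\sum_ic\,e_ie_i^{\top}=I$.

\begin{proof}[Theorem \ref{thm:ugc}]
{\bf The instance.} We start from a long code test in the style of \cite{kkmo}. A \emph{type} is a pair $w=(v,x)$ with $v\in B$ and $x\in\{0,1\}^R$. Choose $u\in A$ uniformly, and choose $k$ independent random neighbors $v_1,\dots,v_k$ of $u$. Draw $y^1,\dots,y^k$ as above, and obtain $x^i$ from $y^i$ by resampling each bit with probability $\gamma$. The outcome is the tuple of types $w_i=(v_i,\rho_{uv_i}(x^i))$, where $\rho(x)_{\rho(j)}=x_j$. All $w_i$ have the same distribution $\mu$.

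Each of the $k$ parts gets $N$ elements, labeled by outcomes in exact proportion to their probabilities. An element has $k$ \emph{slots}, whose types are the entries of its label. So each part has $n_w=kN\mu(w)$ slots of type $w$. For rational $\gamma$, a polynomially large $N$ makes this possible, with all nonzero $n_w$ at least a large constant $L$. We ignore types with $n_w=0$.

Create $n_w$ sets of type $w$. For each part and each $w$ independently, assign these sets to the slots of type $w$ by a uniformly random bijection. A set consists of the $k$ elements that own its slots. Every element lies in $k$ sets.

{\bf The yes-case.} Let $\ell$ satisfy a fraction $1-\delta$ of the edges. Choose the sets of all types $(v,x)$ with $x_{\ell(v)}=1$. There are $N$ of them. An element lies in exactly one chosen set if its $k$ edges are satisfied and bit $\ell(u)$ was not resampled in any $x^i$. This fails for at most a fraction $k(\delta+\gamma)$ of the $kN$ elements. Deleting the chosen sets through those elements leaves a matching of size at least $(1-k^3(\delta+\gamma))N$. We take $\gamma$ and $\delta$ below $\epsilon/(2k^3)$.

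{\bf The no-case.} Let $M=\lceil\beta N\rceil$. The \emph{profile} of a family of $M$ sets is the function $f$ that gives the fraction of chosen sets of each type. Fix $f$ and put $h=\sum_wn_wH(f(w))$. At most $e^h$ families have this profile. In each part, such a family occupies a uniformly random set of slots with profile $f$. By (\ref{eq:binom}), there are at least $e^h/\prod_w(n_w+1)$ such slot sets. Let $K$ be the number of them that contain at most one slot of each element. The expected number of matchings with profile $f$ is at most
\begin{equation}
\label{eq:first}
e^h\Big(Ke^{-h}\prod_w(n_w+1)\Big)^k.
\end{equation}

To bound $K$, let $\lambda=\exp(-(F_k^*)'(\beta))$. We have $\lambda\ge1$, since $F_k^*$ is concave, vanishes at 0 and is negative at $\beta$. Put $\phi_1=f^c$ and $\phi_0=(1-f)^c$. Give an occupied slot of type $w$ the weight $\lambda\phi_1(w)$, and a free one the weight $\phi_0(w)$. For every slot set with profile $f$, the product of all weights is $\lambda^Me^{-ch}$. For an element with label $(w_1,\dots,w_k)$, the configurations with at most one occupied slot have total weight
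\[
Z=\prod_i\phi_0(w_i)+\lambda\sum_i\phi_1(w_i)\prod_{j\ne i}\phi_0(w_j).
\]
Multiply over the elements of a part and apply the inequality of arithmetic and geometric means. This gives
\begin{equation}
\label{eq:K}
K\lambda^Me^{-ch}\le(\E Z)^N,
\end{equation}
where the expectation is over the outcome of the test.

\begin{Claim}
\label{claim:Z}
For all $\gamma,\eta>0$ there is a $\delta>0$, independent of $R$, such that if the game has value at most $\delta$, then $\E Z\le\lambda^\beta e^{F_k^*(\beta)}+\eta$ for every $f$.
\end{Claim}

Substitute (\ref{eq:K}) into (\ref{eq:first}). The powers of $e^h$ cancel, because $1-k+ck=0$. There are at most $\prod_w(n_w+1)$ profiles, and $\sum_w\ln(n_w+1)\le kN\frac{\ln(L+1)}{L}$. So the expected number of matchings of size $M$ is at most
\[
\big(e^{F_k^*(\beta)}+\eta\big)^{kN}\exp\Big(k(k+1)N\frac{\ln(L+1)}{L}\Big).
\]
This is less than $\frac13$ for small $\eta$ and large $L$. $\square$
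\end{proof}

\begin{proof}[Claim \ref{claim:Z}]
Let $\eta'=\eta/(2+2k\lambda)$. For $u\in A$ and $b\in\{0,1\}$, let $g_{u,b}(x)$ be the average of $\phi_b(v,\rho_{uv}(x))$ over the neighbors $v$ of $u$. Call $u$ \emph{bad} if $Tg_{u,0}$ or $Tg_{u,1}$ has a coordinate of influence above $\tau$. The constant $\tau$ is chosen below, in terms of $k$, $\gamma$ and $\eta'$ only.

Label each bad $u$ by such a coordinate $j$. Influences are convex and at most 1. Hence, for at least a fraction $\tau/2$ of the neighbors $v$, the coordinate $\rho_{uv}(j)$ has influence at least $\tau/2$ on $T\phi_0(v,\cdot)$ or $T\phi_1(v,\cdot)$. Each of these functions has total influence at most $1/\gamma$, so $v$ has at most $4/(\tau\gamma)$ such coordinates. Label $v$ by a random one of them. In expectation, the fraction of satisfied edges is at least $\tau^2\gamma/8$ times the fraction of bad vertices. For $\delta=\eta'\tau^2\gamma/8$, at most a fraction $\eta'$ of $A$ is therefore bad.

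Let $u$ be a vertex that is not bad. Put $m_1=m=\E[f(w_1)\mid u]$ and $m_0=1-m$. By Jensen's inequality, $\E(Tg_{u,b})^{1/c}\le m_b$. Let $[t]$ be the point of $[0,1]$ nearest to $t$. Apply Lemma~\ref{lem:inv} to $\Psi=\prod_i[t_i]$, then Lemma~\ref{lem:bl} to $h_i=[Q_{g_{u,b_i}}]$, and then Lemma~\ref{lem:inv} to $\Psi=[t_i]^{1/c}$ for each $i$. For small enough $\tau$ and every $b\in\{0,1\}^k$, we obtain
\[
\E\Big[\prod_i\phi_{b_i}(w_i)\,\Big|\,u\Big]=\E\prod_iTg_{u,b_i}(y^i)\le\prod_im_{b_i}^c+\eta'.
\]
Thus $\E[Z\mid u]\le z+(1+k\lambda)\eta'$, where $z=(1-m)^{ck}+k\lambda\,m^c(1-m)^{c(k-1)}$.

We use the identity $\ln(X+Y)=\max_{t\in[0,1]}\big(H(t)+(1-t)\ln X+t\ln Y\big)$ and the bound $t\ln m+(k-t)\ln(1-m)\le-kH(t/k)$. For $0<m<1$ they give
\begin{align*}
\ln z&=\max_t\Big(H(t)+t\ln(k\lambda)+c\big(t\ln m+(k-t)\ln(1-m)\big)\Big)\\
&\le\max_t\big(F_k^*(t)+t\ln\lambda\big)=F_k^*(\beta)+\beta\ln\lambda.
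\end{align*}
The last step follows from concavity and the choice of $\lambda$. The resulting bound on $z$ extends to $m\in\{0,1\}$ by continuity. Since $Z\le1+k\lambda$ always, the bad vertices add at most $(1+k\lambda)\eta'$ to $\E Z$. The claim follows. $\square$
\end{proof}

\section{Conclusion}

In this paper, we show that 3-Dimensional Matching is hard to approximate within $1.061$, and we improve the hardness factors of $k$-Set Packing for the other small values of $k$. The gain comes from a global count of matchings, which replaces the variable-by-variable guarantee of an amplifier.

Three questions remain. The first is whether the reduction can be derandomized, which would give the same factor under $P\ne NP$. The second is whether a finer estimate of $\nu(\mathcal S(\Phi))$ gives a larger factor, since Theorem~\ref{thm:sound} is only a first moment bound. The third is to locate the threshold for 3DM between $1.061$ and $\frac43$.

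\section*{Appendix}

This appendix lists the values behind Table~\ref{tab:main}. The individual terms are rounded to five decimals.

\medskip\noindent{\bf Values for Theorems \ref{thm:3dm} and \ref{thm:k}.}
\begin{center}
\begin{tabular}{ccc|c|ccc|c|c}
$k$ & $q$ & $|C|$ & $\beta$ & $H(\beta)$ & $\beta\ln|C|$ & $kB_q(\beta)$ & $F_C(\beta)<$ & $1/\beta>$\\ \hline
3 & 2 & 4 & 0.9423 & 0.22059 & 1.30631 & $-1.52766$ & $-0.0007$ & 1.061\\
4 & 3 & 9 & 0.927 & 0.26133 & 2.03683 & $-2.30060$ & $-0.002$ & 1.078\\
5 & 4 & 16 & 0.903 & 0.31844 & 2.50365 & $-2.83048$ & $-0.008$ & 1.107\\
6 & 2 & 8 & 0.861 & 0.40314 & 1.79040 & $-2.20181$ & $-0.008$ & 1.161\\
7 & 2 & 8 & 0.818 & 0.47441 & 1.70098 & $-2.18105$ & $-0.005$ & 1.222
\end{tabular}
\end{center}

\noindent{\bf Values for Theorem \ref{thm:ugc}.}
\begin{center}
\begin{tabular}{c|c|cc|c|c}
$k$ & $\beta$ & $H(\beta/k)$ & $B_k(\beta)$ & $F_k^*(\beta)<$ & $1/\beta>$\\ \hline
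4 & 0.885 & 0.52849 & $-0.53023$ & $-0.001$ & 1.129\\
5 & 0.826 & 0.44819 & $-0.44940$ & $-0.001$ & 1.210\\
6 & 0.774 & 0.38448 & $-0.38567$ & $-0.001$ & 1.291\\
7 & 0.730 & 0.33440 & $-0.33702$ & $-0.002$ & 1.369
\end{tabular}
\end{center}

\end{document}
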